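# The extremal function of a quadratically dense class of matroids is eventually a polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the extremal function of every quadratically dense minor-closed class of matroids equals $\alpha\binom n2+\beta n+\gamma$ for all large $n$, where $\alpha,\beta,\gamma$ are integers. We also show that $\alpha$ is attained by $(\alpha,t)$-frame matroids and that the extremal matroids are highly connected. This settles three conjectures of Geelen, Gerards and Whittle. No representability assumption is needed.

## 1. Introduction

For a minor-closed class $\mathcal M$ of matroids, let $h(n)$ be the maximum size of a simple member of rank at most $n$. A simple $M\in\mathcal M$ is *extremal* if $|M|=h(r(M))$.

By the Growth Rate Theorem of Geelen, Kabell, Kung and Whittle (see [3]), a finite $h$ is linear, quadratic or exponential. Geelen and Nelson [5] found the eventual form of $h$ in the exponential case. In the quadratic case, $\mathcal M$ is called *quadratically dense*, and for some constant $\kappa$ and all $n$,
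$$\binom{n+1}2\le h(n)\le \kappa n^2. \tag{1}$$

An *$(\alpha,t)$-frame matroid* is a matroid with a basis $V\cup T$, where $|T|=t$, such that:

- every fundamental circuit contains at most two elements of $V$;
- for all distinct $u,v\in V$, there are $\alpha$ elements spanned by $T\cup\{u,v\}$ but by neither $T\cup u$ nor $T\cup v$.

Parts (a), (b) and (c) of our main theorem are, respectively, Conjectures 7.4, 7.5 and 7.3 of Geelen, Gerards and Whittle [2].

**Theorem 1.** *Let $\mathcal M$ be a quadratically dense minor-closed class.*

*(a) There are integers $\alpha\ge1$, $\beta$ and $\gamma$ such that $h(n)=\alpha\binom n2+\beta n+\gamma$ for all sufficiently large $n$.*

*(b) For this $\alpha$ and some $t$, the class contains an $(\alpha,t)$-frame matroid of every rank at least $t$.*

*(c) For every $s$, all extremal matroids of sufficiently large rank are vertically $s$-connected.*

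We also describe the extremal matroids. A *$k$-framing* of a matroid $N$ is a pair $(K,B)$ of subsets of $E(N)$ such that:

- $r(K)\le k$;
- in $N/K$, the set $B$ has nullity at most $k$ and contains no circuit of size at most six;
- every element lies in $\operatorname{cl}(K\cup S)$ for some $S\subseteq B$ with $|S|\le2$.

The *weight* of a pair $\{u,v\}\subseteq B$ is the number of points of $N$ spanned by $K\cup\{u,v\}$ but by neither $K\cup u$ nor $K\cup v$.

**Theorem 2.** *With $\mathcal M$ and $\alpha$ as above, there is $k$ such that every extremal matroid has a $k$-framing in which every pair has weight at most $\alpha$, and each element of $B$ lies in at most $k$ pairs of weight less than $\alpha$.*

### Previous results

To our knowledge, the best previous results were the following.

- Geelen and Nelson [4] characterised the classes with $h(n)=\binom{n+1}2$ for large $n$.
- Geelen, Nelson and Walsh [7] treated the classes that, for each nontrivial finite group $\Gamma$, omit some $\Gamma$-lift matroid. For these they obtained (b) and $h(n)=\alpha\binom n2+O(n)$. They found $h$ exactly, in large rank, for several classes whose extremal members are Dowling geometries. Kroeker and Lund [10] extended their bound for complex-representable matroids to all ranks.
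- For matroids represented over a fixed finite field, Grace and van Zwam [9] derived eventual polynomiality from a hypothesis based on the announced matroid minors structure theorem. Nelson and Walsh [11] obtained related conditional results over prime fields. They also showed that (a) implies (c) over finite fields.
- Exact formulas were known for individual classes, including the 2-modular [12] and 3-modular [14] matroids.

Theorem 1 is unconditional and covers every quadratically dense class. Combined with the leading terms found in [7, 13], it gives the following eventual forms. Our proof does not compute $\beta$ and $\gamma$.

| Class | $h(n)$ for large $n$ |
|---|---|
| Real-representable with no $U_{2,\ell+2}$-minor, $\ell\ge3$ | $2\binom n2+\beta n+\gamma$ |
| Representable over $\mathrm{GF}(q)$ and $\mathrm{GF}(q')$, with $q,q'$ coprime | $\gcd(q-1,q'-1)\binom n2+\beta n+\gamma$ |
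| $\Delta$-modular, for any fixed $\Delta$ | $\binom n2+\beta n+\gamma$ |

### Method

We start from the strategy that Paat, Walsh and Xu [14] use for 3-modular matrices, which builds on [4, 7, 12, 13]. A matroid with a spanning clique has few elements whose contraction destroys unexpectedly many points. One certifies that property on a bounded set, and then moves the certificates into the span of a clique.

Their certificates are bounded because 3-modular matroids contain no large spikes. General classes do contain large spikes, and we overcome this as follows. We choose our elements inside a cocircuit of minimum rank $\rho$. The obstructions can then be made bounded by contracting a small multiple of $\rho$ elements, while the connectivity is at least a fixed multiple of $\rho$. It follows that the lines through one suitable element supply a framing of the whole matroid, in which we can count exactly.

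## 2. Preliminaries

Fix $\mathcal M$ satisfying (1). **Define $\alpha$ to be the largest integer such that $h(n)\ge\alpha\binom n2-O(n)$.** By (1), it exists and is positive.

We retain contracted elements as loops. We may assume that $\mathcal M$ is closed under adding loops, since this does not change its simple members.

Write $\operatorname{null}_N(X)=|X|-r_N(X)$. For disjoint $X,Y$ and arbitrary $Z$,
$$\operatorname{null}_N(X\cup Y)=\operatorname{null}_N(X)+\operatorname{null}_{N/X}(Y),$$
$$\operatorname{null}_N(X)\le\operatorname{null}_{N/Z}(X)\le\operatorname{null}_N(X)+r_N(Z).$$
The *girth* of a set is the least size of a circuit in it, or $\infty$ if there is none. Sets $X,Z$ are *skew* if $r(X\cup Z)=r(X)+r(Z)$; in that case $(N/Z)|X=N|X$. A matroid is *vertically $s$-connected* if every partition $(A,A')$ into two nonspanning sets has $r(A)+r(A')-r(N)\ge s-1$. A *spanning clique* is an $M(K_{r(N)+1})$-restriction.

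Let $\varepsilon_N(X)$ be the number of points of $N|X$. Put
$$\nu_N(X)=\varepsilon_N(X)-r_N(X),\qquad \delta_N(X,e)=\varepsilon_N(X)-\varepsilon_{N/e}(X),$$
where $e\in X$ is a nonloop. If $N|X$ is simple, then
$$\delta_N(X,e)=1+\sum_L(|L|-2), \tag{2}$$
summed over the lines $L$ of $N|X$ through $e$. Let $W_N(e)$ be the set of elements other than $e$ that lie in a triangle with $e$.

We use three published results. They are specialised here to $\mathcal M$, which by (1) omits some line, some $U_{s,2s}$, and all projective geometries of large rank.

**Theorem A** (Geelen and Whittle [8]). *For every $m$ there is $\lambda$ such that each $N\in\mathcal M$ with more than $\lambda r(N)$ points has an $M(K_m)$-minor.*

**Theorem B** (Geelen and Nelson [4]; see [14, Theorem 3.2]). *For every $s\ge1$ there is $m$ with the following property. If $N\in\mathcal M$ is vertically $(s+1)$-connected and has an $M(K_m)$-minor, and $r_N(X)\le s$, then $N|X$ is a restriction of a minor of $N$ that has a spanning clique.*

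**Theorem C** (Geelen and Nelson [6, Lemma 6.1]). *There is $m_0$ with the following property. Let $N\in\mathcal M$ have a basis $B$, any two elements of which lie in a triangle. Let $B_1,B_2,B_3\subseteq B$ and $X\subseteq E(N)-B$ be disjoint $m$-element sets such that each $(B-B_i)\cup X$ is a basis. Then $m<m_0$.*

## 3. Framings and spanning cliques

Let $(K,B)$ be a $k$-framing of $N\in\mathcal M$. The *support* of an element $x$ is a minimal set $\operatorname{supp}(x)\subseteq B$ of size at most two that spans $x$ in $N/K$. Subsets of $B$ of size at most six are independent in $N/K$, so
$$S\subseteq B,\quad |S|\le4,\quad x\in\operatorname{cl}(K\cup S)\quad\Longrightarrow\quad\operatorname{supp}(x)\subseteq S. \tag{3}$$
In particular, supports are unique.

Let $w(S)\le h(k+2)$ be the number of points with support $S$. For pairs, this is the weight defined above. The *graph* of the framing has vertex set $B$, and its edges are the pairs of positive weight. A pair is *heavy* if its weight exceeds $\alpha$.

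**Lemma 3.** *For all $k$ and $\theta>0$ there is $\mu$ such that no $k$-framing of a member of $\mathcal M$ has $\mu$ disjoint heavy pairs whose ends all have degree at least $\theta|B|$ in its graph.*

*Proof.* By the maximality of $\alpha$, there is $m\ge2$ with
$$h(m+k)<(\alpha+1)\binom m2. \tag{4}$$
Put $J=m+\binom m2$ and $\mu_0=\lceil2J/\theta^2\rceil$. Suppose that $\mu$ such pairs exist, with $\mu$ large. Choose $B'\subseteq B$ independent in $N/K$ with $|B-B'|\le k$, and take $\mu_0$ of the pairs inside $B'$.

For each of these pairs $xy$, form the product of the neighbourhoods of $x$ and $y$. An element of $B\times B$ lies in at least $2J$ products on average. Hence a proportion at least $J/\mu_0$ of the elements lie in at least $J$ products. Some $J$ products therefore have an intersection $P\times Q$ of size at least $|B|^2J/(\mu_02^{\mu_0})$. Since $|B|\ge2\mu$ is large, $|P|,|Q|\ge k+2J+2m$.

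Label these $J$ pairs $x_iy_i$ for $1\le i\le m$ and $x_{ij}y_{ij}$ for $1\le i<j\le m$. Choose distinct vertices $p_i\in P\cap B'$ and $q_i\in Q\cap B'$ outside the pairs. Let the $i$th tree consist of the path $p_ix_iy_iq_i$, the edges $p_ix_{ij}$ for $j>i$, and the edges $q_iy_{ji}$ for $j<i$. These $m$ trees are disjoint, and the heavy pair $x_{ij}y_{ij}$ joins the $i$th tree to the $j$th.

Let $V\subseteq B'$ be the set of all their vertices. For each tree edge choose an element with that support, and let $F$ be the set chosen. Let $R$ consist of any one vertex from each tree. In $N/K$, the set $F\cup R$ spans the independent set $V$, and $|F|+|R|=|V|$. Thus $F\cup R$ is independent in $N/K$, and $F$ is skew to $K\cup R$ in $N$.

Taking $R$ to contain $x_{ij}$ and $y_{ij}$, we see that the points with support $\{x_{ij},y_{ij}\}$ remain distinct in $N/F$. In $N/(K\cup F)$ the trees become $m$ independent points, and an element with that support forms a triangle with the $i$th and $j$th of them. So different pairs $\{i,j\}$ give different points of $N/F$.

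We obtain at least $(\alpha+1)\binom m2$ points of $N/F$ spanned by $K\cup R$. This contradicts (4). ∎

A *chain* in $N$ is a sequence $(T_1,C_1),\dots,(T_m,C_m)$ in which $C_j$ is a triangle of $N/T_j$, and $T_j\cup C_j\subseteq T_{j+1}$ for $j<m$. It is a chain *in $W$* if every $C_j\subseteq W$. The sets $T_j$ need not lie in $W$. Chains are a variant of the stacks used in [7, 13, 14].

**Lemma 4.** *There is an integer $c$ such that every $N\in\mathcal M$ with a spanning clique has a flat of rank at most $c$, outside which every element $e$ satisfies:*

*(a) every chain in $W_N(e)$ has length at most $c$;*

*(b) $\delta_N(X,e)\le\alpha r_N(X)+c$ for every set $X$ containing $e$.*

*Proof.* **Finding a framing.** Let $B_0$ be a spanning star of the clique. Choose $B_1,B_2,B_3,X_0$ as in Theorem C for the basis $B_0$, with their common size as large as possible. Let $K_0$ be their union, so $|K_0|<4m_0$.

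For $x\notin B_0\cup X_0$, let $S_i$ be the intersection of $B_0-K_0$ with the fundamental circuit of $x$ for the basis $(B_0-B_i)\cup X_0$. If all three $S_i$ had size at least three, we could choose distinct $b_i\in S_i$, add $b_i$ to $B_i$, and add $x$ to $X_0$. This contradicts maximality. Hence every element is spanned by $K_0$ together with at most two elements of $B_0$.

Start with $(K,B)=(K_0,B_0)$. While $B$ contains a circuit of $N/K$ of size at most six, move that circuit from $B$ to $K$. Each move lowers $\operatorname{null}_{N/K}(B)$ by one, so there are fewer than $4m_0$ moves. We end with a $k$-framing, where $k=28m_0$.

Its graph is complete, because the triangle through two elements of $B$ remains a triangle in $N/K$. Let $Z$ be the vertex set of a maximal matching of heavy pairs. Lemma 3 with $\theta=1/2$ gives $|Z|<2\mu$. The required flat is $\operatorname{cl}(K\cup Z)$.

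Fix $e$ outside this flat, and choose $u\in\operatorname{supp}(e)-Z$. The set $K_e=K\cup Z\cup\operatorname{supp}(e)$ spans $e$ and has rank at most $k'=k+2\mu+2$. By (3),
$$\{e,x,y\}\text{ is a triangle}\quad\Longrightarrow\quad u\in\operatorname{supp}(x)\cup\operatorname{supp}(y). \tag{5}$$
In particular, each element of $W_N(e)$ lies in $\operatorname{cl}(K_e\cup v)$ for some $v\in B$.

**Proof of (a).** For $T\supseteq K$, put $\phi(T)=\nu_{N/T}(B)\ge0$. Every nonloop of $N/T$ is spanned by at most two elements of $B$. Contracting it lowers the rank of $B$ by one and its number of points by at least one. Thus $\phi$ is nonincreasing, and $\phi(K)\le k$.

Consider a chain in $W_N(e)$. The rank of $K_e$ drops at most $k'$ times along the successive contractions by $T_1,\ T_1\cup C_1,\ T_2,\dots$. Hence, for all but at most $k'$ indices $j$, the sets $C_j$ and $K_e$ are skew in $N/T_j$.

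For such $j$, the set $C_j$ is a triangle of $N/(T_j\cup K_e)$, and each of its three points meets $B$. Contracting it removes at least three points of $B$ and lowers the rank by two, so $\phi$ decreases. The chain therefore has length at most $k+k'$.

**Proof of (b).** We may assume that $N|X$ is simple. The lines inside $\operatorname{cl}(K_e)$ contribute at most $h(k')$ to (2).

On any other line $L$ through $e$, no element of $L-e$ lies in $\operatorname{cl}(K_e)$. By (5), at least $|L|-2$ elements of $L-e$ have $u$ in their support. Each such support is $\{u,v\}$ with $v\notin Z$, and so has weight at most $\alpha$.

Let $V$ be the set of vertices $v$ that occur in this way. Then $V\subseteq\operatorname{cl}(K\cup X\cup u)$, so $|V|\le r_N(X)+1+k$. Therefore
$$\delta_N(X,e)\le1+h(k')+\alpha\bigl(r_N(X)+1+k\bigr).$$
Taking $c$ large enough completes the proof. ∎

Fix this $c$ for the rest of the paper.

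## 4. Finding short circuits simultaneously

The next lemma uses the standard sampling argument for packing bounds. Davies, Hatzel, Knauer, McCarty and Ueckerdt [1] likewise use packing bounds to find short circuits.

**Lemma 5.** *For every $\eta\in(0,1)$ there is $t(\eta)$ such that each $N\in\mathcal M$ of nullity at least $t(\eta)$ has a circuit of size at most $\eta r(N)+2$.*

*Proof.* Choose $t\ge2$ so large that $t>4\kappa s^2$, where $s=\lceil2\eta^{-1}\ln t\rceil$. Suppose that $N$ has nullity at least $t$ and no such circuit. Take a basis $B$ and a set $Q$ of $t$ other elements. Let $S_1,S_2$ be independent uniform samples of $s$ elements of $B$, drawn with replacement.

Consider a pair $\{x,y\}\subseteq Q$. The circuit in $B\cup x$ has more than $\eta|B|$ elements in $B$, so $S_1$ misses it with probability at most $\exp(-\eta s)$. If $S_1$ meets it, then $(B-S_1)\cup\{x,y\}$ contains at most one circuit. The set $S_2$ misses any such circuit with probability at most $\exp(-\eta s)$.

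Since $t(t-1)\exp(-\eta s)<1$, some choice of $S_1,S_2$ makes $(B-S_1-S_2)\cup\{x,y\}$ independent for all pairs. Then $N/(B-S_1-S_2)$ has at least $t$ points and rank at most $2s$, contradicting (1). ∎

Call a set *$q$-long* if it has nullity at least $q$ and girth greater than $q$.

**Lemma 6.** *For every $p\ge1$ there is $q$ with the following property. If $Y$ is $q$-long in $N\in\mathcal M$, and $r_N(Z)$ is at most the girth of $Y$, then some subset of $Y$ is $p$-long in $N/Z$.*

*Proof.* Put $t=t(1/(4p))$ and $q=p+t+4$. Let $g>q$ be the girth of $Y$. Passing to a subset, assume that $Y$ has nullity exactly $q$ and girth at least $g$.

Choose a maximal sequence of disjoint sets $A_1,\dots,A_j\subseteq Y$ such that each $A_i$ is a circuit of size at most $p$ in $N/(Z\cup A_1\cup\dots\cup A_{i-1})$. Let $A$ be their union. Then
$$j=\operatorname{null}_{N/Z}(A)\le q+r_N(Z)\le2g,$$
so $|A|\le2pg$. If $\operatorname{null}_N(A)\ge t$, then Lemma 5 gives a circuit in $A$ of size at most $g/2+2<g$. Hence $\operatorname{null}_N(A)<t$.

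It follows that $Y-A$ has nullity at least $p$ in $N/A$, and so also in $N/(Z\cup A)$. By maximality, it is $p$-long in $N/(Z\cup A)$.

Let $I$ be a basis of $A$ in $N/Z$. In $N/Z$, the set $(Y-A)\cup I$ has nullity at least $p$. Each of its circuits meets $Y-A$ in a set that is dependent in $N/(Z\cup A)$, and so has more than $p$ elements. ∎

**Lemma 7.** *For every $m\ge0$ and $\eta\in(0,1)$ there is $q\ge2$ with the following property. Let $Y_1,\dots,Y_m$ be $q$-long sets of rank at most $\rho$ in $N\in\mathcal M$, with repetitions allowed. After reordering them, there are sets $Z_j\subseteq Y_j$ such that $Z_j$ is a circuit of $N/(Z_1\cup\dots\cup Z_{j-1})$ and $3\le|Z_j|\le\eta\rho+2$.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. Let $p$ work for $m-1$. Choose $q\ge\max(2,t(\eta))$ large enough for Lemma 6 with this $p$.

Let $Z_1$ be a smallest circuit contained in any of the sets, and call that set $Y_1$. By Lemma 5, $Z_1$ has the required size. Its rank is at most the girth of each $Y_j$. By Lemma 6, each of $Y_2,\dots,Y_m$ has a subset that is $p$-long in $N/Z_1$. Apply induction to these subsets. ∎

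## 5. The structure of extremal matroids

Put $a=\limsup h(n)/n^2$, so $a\ge1/2$. A sequence $(M_i)$ of extremal matroids with ranks $n_i\to\infty$ is *admissible* if
$$\frac{h(n_i)}{n_i^2}\to a,\qquad h(n_i)-h(m)\ge\frac{n_i(n_i-m)}4\quad(0\le m<n_i). \tag{6}$$
Condition (6) implies $h(n_i)>h(n_i-1)$. So any integers $n_i\to\infty$ satisfying (6) are the ranks of an admissible sequence.

**Convention for this section.** Fix an admissible sequence and a nonprincipal ultrafilter on its indices. We suppress the index, writing $M$, $n$ and $W(e)=W_M(e)$. Elements and sets mean sequences of elements and sets. Statements about them are asserted on a set of indices in the ultrafilter, and limits and $O(1)$ are taken along the ultrafilter.

A *constant* does not depend on the index, and a set is *bounded* if its size is at most a constant. With this convention, a sequence of nonnegative integers either equals a constant or tends to infinity.

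Let $D$ be a cocircuit of $M$ of minimum rank, and put $\rho=r(D)$. By (6), $|D|\ge n/4$. Hence $\rho\to\infty$ by (1).

Part (a) of the next lemma sharpens the counting arguments for connectivity in [4, 11].

**Lemma 8.** *(a) There is a constant $\eta_0>0$ such that every partition $(A,A')$ of $E(M)$ into nonspanning sets satisfies $r(A)+r(A')-n\ge\eta_0\rho$.*

*(b) For every constant $s\ge1$ there is a constant $\eta\in(0,1)$ with the following property. If $|F|\le\eta\rho$ and $|X|\le s$, then $(M/F)|X$ is a restriction of a member of $\mathcal M$ with a spanning clique.*

*Proof.* (a) Otherwise a partition minimising $\lambda=r(A)+r(A')-n$ has $\lambda/\rho\to0$. Assume $r(A)\le r(A')$. Since $A$ contains a cocircuit, $r(A)\ge\rho$. Thus $n-r(A')=r(A)-\lambda\ge r(A)/2$, and
$$\kappa r(A)^2\ge|A|\ge h(n)-h(r(A'))\ge n\,r(A)/8.$$
So $x=\lim r(A)/n$ and $y=\lim r(A')/n$ are positive, and $x+y=1$. Now $h(n)\le h(r(A))+h(r(A'))$ gives $a\le a(x^2+y^2)<a$, a contradiction.

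(b) Take $\eta\le\eta_0/2$. Consider a partition $(A,A')$ into nonspanning sets of $M/F$. By moving loops, assume $F\subseteq A$. Both parts are nonspanning in $M$, so
$$r_{M/F}(A)+r_{M/F}(A')-r(M/F)\ge\eta_0\rho-|F|\ge\eta_0\rho/2.$$
Hence $M/F$ is vertically $(s+1)$-connected.

Let $M/F$ have $P$ points, and put $f=\lceil\eta n\rceil\le2\eta n$. Divide the points into at most $P/f+1$ groups of size at most $f$. Each group together with $F$ spans a flat of $M$ of rank at most $2f$, and these flats cover $M$. Therefore
$$n^2/4\le|M|\le4\kappa f^2(P/f+1),$$
which gives
$$P\ge\Bigl(\frac1{32\kappa\eta}-2\eta\Bigr)n.$$
For a small enough constant $\eta$, Theorem A supplies the clique minor required by Theorem B. ∎

We need three definitions.

- An element $e$ is *light* if $\delta_M(X,e)\le\alpha r(X)+c$ for every bounded $X$ containing $e$.
- A bounded set $K_0$ *settles* $e$ if $e\in K_0$ and there is no bounded $K\supseteq K_0$ for which $W(e)$ contains a triangle of $M/K$.
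- An element $e$ is *tame* if there are a set $K_0$ settling $e$ and a constant $q$ such that $\nu_{M/K}(W(e))\le q$ for every bounded $K\supseteq K_0$.

Let $B(e,K)\subseteq W(e)$ be the ground set of a simplification of $(M/K)|W(e)$. Its nullity in $M/K$ is $\nu_{M/K}(W(e))$. If $K$ is bounded and contains a set settling $e$, then
$$\text{the girth of }B(e,K)\text{ in }M/K\text{ tends to infinity}. \tag{7}$$
Indeed, contracting all but three elements of a bounded circuit would give a forbidden triangle.

**Lemma 9.** *Some element of $D$ is both light and tame.*

*Proof.* The set $D$ contains an independent set of size $2c+1$. It therefore suffices to show that every independent $S\subseteq D$ of size $c+1$ contains a light element and contains a tame element.

Suppose that no element of $S$ is light. Take a bounded witness for each, and let $X$ be their union. Lemma 8(b) with $F=\varnothing$ places $M|X$ in a member of $\mathcal M$ with a spanning clique. Since $S$ lies in no flat of rank at most $c$, this contradicts Lemma 4(b).

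Now suppose that no element of $S$ is tame. Put $m=(c+1)^2$, and take $\eta$ from Lemma 8(b) for $s=c+1+6m$.

**Step 1: a common chain.** We construct a chain $(T_j,C_j)_{j=1}^m$ in $M$ such that:

- $S\subseteq T_1$ and $|T_m\cup C_m|\le\eta\rho$;
- each $e\in S$ is assigned $c+1$ of the triangles, all contained in $W(e)$.

Let $S_1$ consist of the elements of $S$ that no bounded set settles, and put $S_2=S-S_1$. For $e\in S_1$, every bounded set is contained in a bounded $T$ for which $W(e)$ contains a triangle of $M/T$. Starting from $S$ and using this repeatedly, we build a chain of bounded sets with all the triangles required for $S_1$.

Take $q_1$ from Lemma 7 for $(c+1)|S_2|$ sets and the parameter $\eta/(2m)$. Take $q_2$ from Lemma 6 for $p=q_1$. Each $e\in S_2$ is settled but not tame. By (7), there is a bounded $K_e$ such that, in $M/K_e$, the set $B(e,K_e)$ has nullity at least $q_2$ and girth tending to infinity.

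Let $K$ be a bounded set containing $S$, all the $K_e$, and all sets in the chain so far. Apply Lemma 6 with $N=M/K_e$ and $Z=K$. For each $e\in S_2$, it gives a set $Y_e\subseteq W(e)$ that is $q_1$-long in $M/K$.

A triangle through $e\in D$ contains a second element of the cocircuit $D$. Hence $W(e)\subseteq\operatorname{cl}(D)$, and each $Y_e$ has rank at most $\rho$.

Apply Lemma 7 in $M/K$ to $c+1$ copies of each $Y_e$, obtaining $Z_1,Z_2,\dots$. For each $j$ in turn, choose a three-element set $C\subseteq Z_j$ and append
$$\bigl(K\cup Z_1\cup\dots\cup Z_{j-1}\cup(Z_j-C),\ C\bigr)$$
to the chain. The completed chain satisfies $|T_m\cup C_m|\le|K|+\eta\rho/2+2m\le\eta\rho$.

**Step 2: making the chain bounded.** Put $U_0=S$ and $U_j=T_j\cup C_j$. Let $I_j$ be a basis of $T_j$ in $M/U_{j-1}$, and put
$$F=I_1\cup\dots\cup I_m,\qquad T'_j=S\cup C_1\cup\dots\cup C_{j-1}.$$
Then $|F|\le\eta\rho$.

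For each $j\ge0$, the set $I_{j+1}\cup\dots\cup I_m$ is independent in $M/U_j$. By induction, $T'_j\cup I_1\cup\dots\cup I_j$ is a spanning subset of $T_j$. It follows that $S$ is independent in $M/F$, and that $(T'_j,C_j)_{j=1}^m$ is a chain in $M/F$.

If $C_j$ is assigned to $e$ and $x\in C_j$, choose a triangle $\{e,x,x'\}$ of $M$. Since $x$ is a nonloop of $M/(F\cup S)$, the pair $\{e,x\}$ is independent in $M/F$. So this triangle remains a triangle in $M/F$.

Let $X$ consist of $S$ and all these elements $x,x'$. Then $|X|\le s$. By Lemma 8(b), $(M/F)|X$ is a restriction of some $N\in\mathcal M$ with a spanning clique. In $N$, the set $S$ has rank $c+1$, and for every $e\in S$ there is a chain of length $c+1$ in $W_N(e)$. This contradicts Lemma 4(a). ∎

**Proposition 10.** *We have $h(n)-h(n-1)\le\alpha n+O(1)$. If also $h(n)-h(n-1)\ge\alpha n-O(1)$, then for some constant $k$ there is a $k$-framing $(K,B)$ of $M$ such that the girth of $B$ in $M/K$ tends to infinity.*

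*Proof.* Let $e$ be light and tame, and let $K_0$ witness tameness. Put $B_0=B(e,K_0)$, so $|B_0|\le r(W(e))+O(1)$.

For $v\in B_0$, let $d_v$ be the sum of $|L|-2$ over the lines $L$ through $e$ that are contained in $\operatorname{cl}(K_0\cup v)$ but not in $\operatorname{cl}(K_0)$. Then $d_v\le h(|K_0|+1)$, and (2) gives
$$\delta_M(E(M),e)=\sum_{v\in B_0}d_v+O(1).$$

Suppose that $V\subseteq B_0$ has constant size $j$, and that $d_v\ge\alpha+1$ for all $v\in V$. Lightness, applied to the bounded set $\operatorname{cl}(K_0\cup V)$, gives
$$(\alpha+1)j\le\alpha(|K_0|+j)+c.$$
So at most $\alpha|K_0|+c$ of the numbers $d_v$ exceed $\alpha$. Consequently,
$$h(n)-h(n-1)\le\delta_M(E(M),e)\le\alpha\,r(W(e))+O(1). \tag{8}$$
This proves the first assertion.

Under the additional hypothesis, (8) gives $r(W(e))\ge n-O(1)$. Enlarge $K_0$ by a bounded set so that $W(e)$ spans $M/K_0$. By tameness, we can choose a bounded $K\supseteq K_0$ that maximises the constant $\nu_{M/K}(W(e))$. Put $B=B(e,K)$.

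Suppose that some $x$ is not spanned in $M/K$ by at most two elements of $B$. Contracting $x$ leaves $B$ simple and lowers its rank by one. This increases $\nu$, contrary to the choice of $K$. Together with (7), this shows that $(K,B)$ is the required framing. ∎

**Proposition 11.** *Suppose that $h(n)-h(n-1)\ge\alpha(n-1)+b$ for an integer constant $b$. Then:*

*(a) there is a constant $b'$ such that $h(m)\ge\alpha\binom m2+bm-b'$ for all integers $m\ge0$;*

*(b) for some $t$, the class $\mathcal M$ contains an $(\alpha,t)$-frame matroid of every rank at least $t$;*

*(c) for some constant $k$, the matroid $M$ has a $k$-framing as in Theorem 2.*

*Proof.* Take the $k$-framing $(K,B)$ from Proposition 10. Then $d=n-|B|$ is a constant. For $U\subseteq B$, put $E[U]=\{x:\operatorname{supp}(x)\subseteq U\}$.

**Step 1.** We find a bounded $X\subseteq B$ such that
$$|E[U]|\le h(|U|+d)\qquad\text{whenever }X\subseteq U\subseteq B. \tag{9}$$

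Let $Q=(M/K)|B$, so $r(Q^*)\le k$. Successively choose five independent sets of $Q^*$, each maximal among the elements not yet chosen. Let $X$ be their union.

Every circuit $C$ of $Q$ has at least five elements in $X$. This is clear if $C\subseteq X$. Otherwise, each of the five sets spans an element of $C-X$ in $Q^*$, and so meets the cocircuit $C$ of $Q^*$.

Thus, if $X\subseteq U\subseteq B$ and $S\subseteq U$ has size at most four, then $(B-U)\cup S$ is independent in $M/K$. Hence $B-U$ is independent in $M$ and skew to every pair of elements of $E[U]$. So $E[U]$ is simple in $M/(B-U)$, which has rank $|U|+d$. This proves (9).

**Step 2.** Taking $U=B-v$ in (9), for $v\in B-X$, gives
$$w(v)+\sum_{u\in B-v}w(uv)\ge h(n)-h(n-1)\ge\alpha(n-1)+b. \tag{10}$$
Weights are bounded, so all these vertices have degree at least $\theta|B|$ for some constant $\theta>0$. By Lemma 3, a maximal matching of heavy pairs in $B-X$ is bounded. Adding its vertices to $X$ gives a bounded set $Z$ such that $B-Z$ contains no heavy pair.

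Put $\sigma=|Z|+d$. For $v\in B-Z$, define
$$w'(v)=w(v)+\sum_{u\in Z}w(uv),\qquad \operatorname{def}(v)=\sum_{u\in B-Z-v}\bigl(\alpha-w(uv)\bigr).$$
Every term of the second sum is nonnegative, and (10) becomes
$$w'(v)\ge\alpha\sigma+b+\operatorname{def}(v). \tag{11}$$
Since $w'(v)\le(|Z|+1)h(k+2)$, the numbers $\operatorname{def}(v)$ are bounded by a constant. So the pairs in $B-Z$ of weight less than $\alpha$ form a graph of bounded maximum degree.

Every bounded subset of $B$ is independent in $M/K$. It follows that $(K\cup Z,B-Z)$ is a $(k+|Z|)$-framing, in which $x$ has support $\operatorname{supp}(x)-Z$. The weights of pairs in $B-Z$ are unchanged. This proves (c).

**Step 3.** We continue to use the framing $(K,B)$. For any constant $j\ge0$, we can greedily choose $I\subseteq B-Z$ of size $j$ in which all pairs have weight exactly $\alpha$. The restriction $M|E[I]$ is an $(\alpha,t)$-frame matroid of rank $t+j$, where $t=r(K)$. This proves (b).

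By (9) and (11),
$$h(j+\sigma)\ge|E[Z\cup I]|\ge\alpha\binom j2+j(\alpha\sigma+b).$$
With $m=j+\sigma$, the right side equals
$$\alpha\binom m2+bm-\frac{\alpha\sigma(\sigma-1)}2-b\sigma.$$
Since $\sigma$ does not depend on $j$, this proves (a). ∎

## 6. Proof of Theorems 1 and 2

Limits now have their ordinary meaning. A *record* of a function on the nonnegative integers is an argument at which it exceeds all earlier values.

**The leading coefficient.** Put $a_i=a-1/(4i)\ge1/4$ for $i\ge1$. The function $h(m)-a_im^2$ is unbounded above, so it has a record $n_i\ge i$. Then
$$h(n_i)-h(m)\ge a_i(n_i^2-m^2)\qquad(0\le m<n_i).$$
This implies (6), and also $h(n_i)-h(n_i-1)\ge a_i(2n_i-1)$. Proposition 10 gives $2a\le\alpha$. By the definition of $\alpha$, we conclude that $h(n)/n^2\to a=\alpha/2$.

The first condition in (6) is now automatic. This gives the following criterion.

> Fix an integer $b$, and put $g_b(n)=h(n)-\alpha\binom n2-bn$. If $n_i\to\infty$ and $g_b(n_i)\ge g_b(m)-O(1)$ uniformly for $m<n_i$, then (6) holds after discarding finitely many terms.

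Indeed, in that case
$$h(n_i)-h(m)\ge(n_i-m)\Bigl(\frac{\alpha(n_i-1)}2+b\Bigr)-O(1). \tag{12}$$

**The linear coefficient.** By the definition of $\alpha$, some $g_b$ is bounded below. Suppose that all of them are. Then each tends to infinity, so for every $i\ge1$ we can choose a record $n_i\ge i$ of $g_i$.

Inequality (12) holds with $b=i$ and no error term, so these $n_i$ satisfy (6). But
$$h(n_i)-h(n_i-1)\ge\alpha(n_i-1)+i,$$
contradicting Proposition 10. Hence there is a largest integer $\beta$ for which $g=g_\beta$ is bounded below.

**The constant term.** Suppose that $g(n)>g(n-1)$ for infinitely many $n$. If $g$ is bounded, let the $n_i$ be these arguments. Otherwise, let the $n_i$ be its records. In both cases the criterion gives an admissible sequence, and
$$h(n_i)-h(n_i-1)\ge\alpha(n_i-1)+\beta+1.$$
By Proposition 11(a), $g_{\beta+1}$ is bounded below, contradicting the choice of $\beta$.

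So $g$ is eventually nonincreasing. It is integer-valued and bounded below, and is therefore eventually a constant $\gamma$. This proves Theorem 1(a).

**The remaining assertions.** By part (a), there are extremal matroids of every large rank. Since $g$ is bounded, every sequence of extremal matroids with ranks tending to infinity is admissible after discarding finitely many terms. Such a sequence satisfies the hypothesis of Proposition 11 with $b=\beta$.

Proposition 11(b) now gives Theorem 1(b). If Theorem 1(c) failed for some $s$, a sequence of counterexamples with ranks tending to infinity would contradict Lemma 8(a), since $\rho\to\infty$.

Finally, suppose that Theorem 2 fails. For each $i$, choose an extremal $M_i$ with no framing of the stated kind for $k=i$. Then $r(M_i)>i$, since otherwise $(E(M_i),\varnothing)$ would be such a framing. The sequence $(M_i)$ contradicts Proposition 11(c). ∎
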